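\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb, hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\newtheorem*{notation}{Notation}
\newtheorem*{induction}{Induction statement}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ic}{\mathcal}
\newcommand{\dist}{\operatorname{dist}}

\title{Carleson's Theorem for Lacunary Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Fourier integral of a function in $L^p(\R^2)$, $1<p<\infty$, converges almost everywhere when it is summed over the dilates of the lacunary polygon, and that the associated maximal operator is bounded on $L^p$. This settles a conjecture from Lacey's survey of Carleson's theorem. The same conclusions hold for double Fourier series, and for lacunary polygons of every finite order. To our knowledge, no such result was available for any polygon with infinitely many sides, even in $L^2$.

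The proof is an induction: localized and vector-valued estimates for polygons of one order produce estimates of the same form for the next order.
\end{abstract}

\maketitle

\section{Introduction}

The almost everywhere convergence of the Fourier series of an $L^p$ function of one variable, $p>1$, is due to Carleson \cite{Car} and Hunt \cite{Hunt}. In two variables the answer depends on the shape of the region of summation. If $P\subset\R^2$ is a compact convex set with the origin in its interior, we write
\[
S_\lambda f(z)=\int_{\lambda P}\hat f(\zeta)e^{2\pi i z\cdot\zeta}\,d\zeta,\qquad S_P^*f(z)=\sup_{\lambda>0}|S_\lambda f(z)|.
\]
The square was treated by Tevzadze \cite{Tev} and Sj\"olin \cite{Sj}, and general polygons by Fefferman.

\begin{theorem}[C. Fefferman \cite{Fef}]\label{thm:Fef}
If $P$ is a polygon with finitely many sides, then $S^*_P$ is bounded on $L^p(\R^2)$ for $1<p<\infty$.
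\end{theorem}

On the sector subtended by one side, $S_P^*$ is a one-dimensional Carleson operator in the direction normal to that side. Theorem \ref{thm:Fef} follows by adding up the sectors, so the constant obtained grows with the number of sides. For the disc, a single operator $S_\lambda$ is already unbounded on $L^p$ when $p\neq2$ \cite{FefBall}, and almost everywhere convergence in $L^2$ is a famous problem.

The classical intermediate example is the \emph{lacunary polygon} $P_{lac}$, the closed convex hull of the points $\pm e^{\pm i\pi 2^{-j}}$, $j\geq1$. Convergence in norm is well understood for it.

\begin{theorem}[C\'ordoba, R. Fefferman \cite{CF}; Nagel, Stein, Wainger \cite{NSW}]\label{thm:CF}
The characteristic function of $P_{lac}$ is a Fourier multiplier of $L^p(\R^2)$ for $1<p<\infty$.
\end{theorem}

A bilinear counterpart was obtained by Demeter and Gautam \cite{DG}. In Theorem \ref{thm:CF} the sectors are added up by Littlewood--Paley theory, and this is no longer possible when $\lambda$ depends on the point $z$. The following question appears, as a conjecture, among the open problems in Lacey's survey \cite{Lac}.

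\begin{question}\label{Q1}
Is $S^*_{P_{lac}}$ bounded on $L^2(\R^2)$ and, more generally, on $L^p(\R^2)$?
\end{question}

The higher-dimensional Carleson theorems of \cite{Sj}, \cite{Roos}, \cite{ZK} and \cite{Bec} do not apply here, since the multiplier is singular along segments with infinitely many directions. On the other hand, Sj\"ogren and Sj\"olin \cite{SS} extended the theory behind Theorem \ref{thm:CF} to iterated lacunary sets of directions. This suggests a second question.

\begin{question}\label{Q2}
What happens if each side of $P_{lac}$ is replaced by a lacunary sequence of sides, and this operation is repeated finitely many times?
\end{question}

We show that in both situations the maximal operator is bounded for all $1<p<\infty$. Let $\Omega\subset\R/2\pi\Z$ be closed, and assume that the convex hull $P_\Omega$ of $\{e^{i\alpha}:\alpha\in\Omega\}$ has the origin in its interior. By an \emph{arc} we mean an open arc with endpoints in $\Omega$. A \emph{side} is an arc that does not meet $\Omega$.

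\begin{definition}\label{def:order}
Fix $0<\kappa\le 1/2$. The arcs of order $0$ are the sides. An arc has order $d+1$ if it is a side, or if it can be written as $\alpha\pm(0,b_1)$ and there is a sequence $(b_j)_{j\ge1}$ with
\begin{equation}\label{eq:ratio}
\kappa\le b_{j+1}/b_j\le1-\kappa
\end{equation}
such that each of its \emph{children} $\alpha\pm(b_{j+1},b_j)$ is an arc of order $d$. We call $P_\Omega$ a \emph{lacunary polygon of order $D$} if the circle is, up to finitely many points, a finite disjoint union of arcs of order $D$.
\end{definition}

An arc of order $d$ also has order $d+1$. The polygon $P_{lac}$ has order $1$. The angles $0$, $\pi/2$ and $\pi(2^{-k_1}+\dots+2^{-k_l})$, with $l\le D$ and $2\le k_1<\dots<k_l$, give after reflection in the axes a polygon of order $D$. Our main result is the following.

\begin{theorem}\label{thm:main}
If $P$ is a lacunary polygon of finite order, then
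\[
\|S_P^*f\|_{L^p(\R^2)}\le C_{P,p}\|f\|_{L^p(\R^2)}\qquad\text{for all }1<p<\infty.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $P$ be as above and $1<p<\infty$. If $f\in L^p(\R^2)$, then $S_\lambda f\to f$ almost everywhere as $\lambda\to\infty$. If $f\in L^p(\mathbb T^2)$, then
\[
\lim_{\lambda\to\infty}\sum_{k\in\Z^2\cap\lambda P}\hat f(k)e^{2\pi ik\cdot z}=f(z)\quad\text{for almost every }z,
\]
and the maximal operator of these sums is bounded on $L^p(\mathbb T^2)$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The condition $p>1$ cannot be removed: Kolmogorov's divergent series, regarded as a series in two variables, diverges when summed over $\lambda P_{lac}$.
\item Both inequalities in \eqref{eq:ratio} are used in the proof. Our constants grow with the order, and we make no claim about the disc.
\end{enumerate}
\end{remark}

\subsection*{The method}
The layout of our induction follows that of the helicoidal method of Benea and Muscalu \cite{BM}, whose principle is to carry through an induction a \emph{localized} estimate, expressed in terms of sizes. A stopping time governed by these sizes makes it possible to add up a family of operators, and the sum satisfies a localized estimate of the same type, so that the step can be repeated. In \cite{BM} the induction is on the number of iterated vector spaces. The resulting inequalities are applied to tensor products with paraproducts, by dominating a Littlewood--Paley sum by its square function.

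Our induction is on the order of the polygon, and our sizes are measures in the parameter $\lambda$ which vary slowly along segments normal to the sides. The new difficulty is that the passage from a sum to its square function must be made under the supremum in $\lambda$. We do this with a stopping time that cuts the range of $\lambda$ into a controlled number of intervals. Segments with different directions are transversal, and as a result, at most points, the sizes on each interval are small \emph{in all directions but one}. The exceptional direction is kept as it is, and the others are summed by a chaining argument.

Several other ideas are borrowed. The induction starts from the variational Carleson theorem \cite{OSTTW}. The martingale inequality of Chang, Wilson and Wolff \cite{CWW} was applied to maximal multiplier operators in \cite{GHS}. Setting aside the large summands in a chaining argument goes back to Ossiander \cite{Oss}. Our use of transversality is in the spirit of the classical covering arguments for lacunary rectangles, and we combine it with Lenglart's comparison of an increasing process with its compensator \cite{Len}.

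Section \ref{sec:classical} contains the results that we quote, the model operator and the induction statement. Localized estimates for the basic operators are proved in Section \ref{sec:localized}. The stopping time is performed in Section \ref{sec:stopping}, and the directions are summed in Section \ref{sec:summing}. Section \ref{sec:proof} closes the induction.

\section{Some Classical Results and the Induction Statement}\label{sec:classical}

\begin{notation}
We write $z=(x,y)$, $\zeta=(\xi,\eta)$ and $v_\alpha=(\cos\alpha,\sin\alpha)$. The uncentered maximal operator along the lines with direction $v_\alpha$ is $M_\alpha$, and convolution along these lines is $*_\alpha$. For $L>0$, let
\[
\chi_L(t)=L^{-1}(1+|t|/L)^{-2},\qquad\text{so that}\qquad \chi_L(s+t)\le(1+|t|/L)^2\chi_L(s).
\]
We denote by $\ic D^0$ the dyadic mesh, and by $\ic D^1$ the shifted mesh of intervals $2^m([0,1)+l+(-1)^m/3)$, $m,l\in\Z$. At scale $2^m$, the endpoints of the two meshes are at least $2^m/3$ apart.
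\end{notation}

We use two theorems as black boxes. For a function $g$ on the line, put $C_\lambda g(x)=\int_{-\infty}^\lambda\hat g(\xi)e^{2\pi ix\xi}d\xi$. The $3$-variation of a family $(u_\lambda)$ is the supremum of $(\sum_i|u_{\lambda_{i+1}}-u_{\lambda_i}|^3)^{1/3}$ over increasing sequences $(\lambda_i)$.

\begin{theorem}[\cite{OSTTW}, \cite{HY}]\label{thm:1D}
The $3$-variation of $(C_\lambda g)_{\lambda\in\R}$ has $L^2$ norm $\lesssim\|g\|_2$. The operator $\sup_\lambda|C_\lambda g|$ is bounded on $L^p(U)$ for $1<p<\infty$ and $U\in A_p$, with a bound depending only on $p$ and on an upper bound for $[U]_{A_p}$.
\end{theorem}

A closed null set of angles $\Theta'$ is a \emph{successor} of $\Theta$ if $|\alpha-\alpha'|\geq c\dist(\alpha,\Theta)$ for some $c>0$ and all distinct $\alpha,\alpha'\in\Theta'$. A set is \emph{iterated lacunary} if it is obtained from a point by passing finitely many times to a successor.

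\begin{theorem}[Sj\"ogren, Sj\"olin \cite{SS}]\label{thm:SS}
Let $\Theta$ be a finite union of iterated lacunary sets, and $1<p<\infty$. Then $M_\Theta=\sup_{\alpha\in\Theta}M_\alpha$ is bounded on $L^p(\R^2)$. Moreover, the multipliers that are equal to one of the constants $0,1,-1$ on each sector complementary to $\Theta$ are uniformly bounded on $L^p(\R^2)$.
\end{theorem}

From now on $P=P_\Omega$ has order $D$, and $\Theta$ consists of $\Omega$, the midpoints of the sides, and the rotations of all these angles by $\pi/2$. By \eqref{eq:ratio}, Theorem \ref{thm:SS} applies to $\Omega$ and to $\Theta$. Implicit constants may depend on $P$ and on the Lebesgue exponents.

\subsection{Model operator}\label{sec:model}
Let $\rho$ be the gauge of $P$, so that $S_\lambda$ has multiplier $\one_{\{\rho\le\lambda\}}$. Over a side with midpoint $\alpha$ and length $b$ we have
\begin{equation}\label{eq:gauge}
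\rho(\zeta)=v_\alpha\cdot\zeta/\cos(b/2).
\end{equation}
Choose $\varphi\in C_c^\infty(\R^2)$ supported in $P$ and equal to $1$ near $0$, and $\psi\in C_c^\infty(\R^2\setminus\{0\})$ with $\varphi+\psi=1$ on $2P$. Then
\begin{equation}\label{eq:annulus}
\one_{\lambda P}=\varphi(2^{-m}\cdot)+\psi(2^{-m}\cdot)\one_{\lambda P}\qquad\text{for }2^m\le\lambda\le2^{m+1}.
\end{equation}
The first term is controlled by the Hardy--Littlewood maximal operator.

By repeatedly splitting off finitely many children, we may assume that each of the finitely many arcs in Definition \ref{def:order} is a side or has length at most $1/2$. Fix one of them, and let $\ic A_D$ consist of this arc alone. Let $\ic A_d$ be the collection of children of the arcs in $\ic A_{d+1}$, where a side is its own only child. Fix also a finite set $\ic F\subset\ic A_0$ of sides, and discard the arcs that contain no member of $\ic F$. For an arc $\Gamma$ and $m\in\Z$, define
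\[
\widehat{f_{\Gamma,m}}(\zeta)=\psi(2^{-m}\zeta)\hat f(\zeta)\sum_{\Gamma'\in\ic F,\ \Gamma'\subset\Gamma}\one_{\Gamma'}(\arg\zeta),\qquad f_\Gamma=f_{\Gamma,0}.
\]
Theorem \ref{thm:SS}, the usual Littlewood--Paley inequality and Khintchine's inequality give
\begin{equation}\label{eq:LP}
\Big\|\Big(\sum_{m}\sum_{\Gamma\in\ic A_d}|f_{\Gamma,m}|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,\qquad1<p<\infty.
\end{equation}

Let $k_*\ge1$ be so large that $2^{-k_*}\le|\Gamma|^2/4$ for all $\Gamma\in\ic F$. Consider the open dyadic subintervals of $(1,2)$. The midpoints of those of length $2^{-k_*}$ form a set $\Lambda$. The midpoints of the longer ones are called \emph{nodes}. Each node $c$ is the midpoint of exactly one dyadic interval $\omega_c$, and we put $L_c=1/|\omega_c|$. The nodes and the points of $\Lambda$ alternate. Our model operators are
\[
T_{\Gamma,m}f=\max_{\lambda\in\Lambda}|S_{2^m\lambda}f_{\Gamma,m}|,\qquad T_\Gamma=T_{\Gamma,0}.
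\]
No implicit constant will depend on $\ic F$, on $k_*$ or on $\Gamma$.

\subsection{Sizes and stopping times}\label{sec:sizes}

\begin{definition}
A \emph{size with direction} $\alpha$ is a family $\mu=(\mu_c)$ of measurable functions $\R^2\to[0,\infty]$, indexed by the nodes, such that
\begin{equation}\label{eq:slow}
\mu_c(z+tv_\alpha)\le(1+|t|/L_c)^2\mu_c(z)\qquad\text{for all }z,t.
\end{equation}
A size with directions in a set of angles is a finite sum of sizes, each having a direction in that set. For an interval $J$ we write
\[
\mu(J,z)=\sum_{c\in J}\mu_c(z),\qquad\text{and we put}\qquad\|\mu\|=\sum_c\|\mu_c\|_1.
\]
\end{definition}

\begin{definition}\label{def:loc}
A family $(u_\lambda)_{\lambda\in\Lambda}$ of functions on $\R^2$ is \emph{localized} along a set of directions, with constants $(A,B)$, if for every $0<\epsilon\le1$ there are a size $\mu$ with directions in that set and a function $e\geq0$ such that $\|\mu\|\le\epsilon^{-A}B^2$, $\|e\|_2\le\epsilon B$, and
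\[
|u_\lambda(z)-u_{\lambda'}(z)|^2\le\mu((\lambda,\lambda'),z)+e(z)^2\qquad\text{for all }z\text{ and all }\lambda<\lambda'\text{ in }\Lambda.
\]
\end{definition}

We will use the following selection procedure twice. Let $\ic Q_k$, $0\le k\le k_*$, be countable partitions of a measure space, with $\ic Q_k$ finer than $\ic Q_{k+1}$. A \emph{tile} is a pair $(Q,c)$, where $c$ is a node, $L_c=2^k$ and $Q\in\ic Q_k$. Given a collection of tiles, the \emph{cuts} at a point $z$ are the nodes $c$ of those tiles $(Q,c)$ in the collection for which $z\in Q$. Removing the cuts from $(1,2)$ leaves open intervals, which we call the \emph{cells} at $z$.

The tiles are examined in the order $k=k_*-1,\dots,0$. When we reach $(Q,c)$, the cuts already made inside $\omega_c$ are the same at all points of $Q$. The \emph{window} of $(Q,c)$ is the largest open subinterval of $\omega_c$ that contains $c$ and none of these cuts. We decide whether to select the tile by a test on its window. No cut other than $c$ can later fall inside $\omega_c$, so the window of a selected tile contains exactly one cut. By ordering the cuts and taking every other one, we find that
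\begin{equation}\label{eq:overlap}
\begin{gathered}
\text{for each $z$, the windows of the selected tiles $(Q,c)$ with $z\in Q$}\\
\text{form two families of disjoint intervals.}
\end{gathered}
\end{equation}

\subsection{A few technical lemmas}
We say that sublinear operators $R_i$ satisfy \emph{uniform weighted bounds} if, whenever $U>0$ and $M_\Theta U\le CU$, they are bounded on $L^2(U)$ and on $L^2(U^{-1})$ with constants depending only on $C$. Such weights $U^{\pm1}$ belong to $A_2$ uniformly on almost all lines with directions in $\Theta$. Hence the operators $M_\alpha$, and the Carleson operators acting in the directions $\alpha\in\Theta$, satisfy uniform weighted bounds.

\begin{lemma}\label{lem:vv}
If the operators $R_i$ satisfy uniform weighted bounds, then for $1<p<\infty$
\[
\Big\|\Big(\sum_i|R_ig_i|^2\Big)^{1/2}\Big\|_p\lesssim\|G\|_p,\qquad G=\Big(\sum_i|g_i|^2\Big)^{1/2}.
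\]
\end{lemma}

\begin{proof}
We use Rubio de Francia's algorithm. For $1<q<\infty$ and $0\le h\in L^q$, the function $U=\sum_{l\ge0}(2\|M_\Theta\|_{q\to q})^{-l}M_\Theta^lh$ satisfies $U\geq h$, $\|U\|_q\le2\|h\|_q$ and $M_\Theta U\lesssim U$. If $p>2$, we apply this to a dualizing function $h\in L^{(p/2)'}$. If $p<2$, we take $h=G^{2-p}$ and $q=p/(2-p)$. By H\"older's inequality, the square of the left-hand side is then at most
\[
\|U\|_q\int\sum_i|R_ig_i|^2U^{-1}\lesssim\|U\|_q\int G^2U^{-1}\lesssim\|G\|_p^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:interp}
Let $T$ and $W$ be nonnegative sublinear operators, with $W$ bounded on $L^p$ for all $1<p<\infty$. Assume that for all $\sigma>0$ and all integers $n\geq1$
\[
|\{Tf>Cn\sigma,\ Wf\le\sigma\}|\lesssim2^{-n/2}\sigma^{-2}\|f\|_2^2.
\]
Then $T$ is bounded on $L^p$ for all $1<p<\infty$.
\end{lemma}

\begin{proof}
If $|f|\le\one_G$ and $s>0$, the choice $\sigma=s/(Cn)$ gives
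\[
|\{Tf>s\}|\lesssim\big((n/s)^q+2^{-n/2}(n/s)^2\big)|G|,\qquad1<q<\infty.
\]
Take $n=\lceil4p(1+|\log_2s|)\rceil$, with a fixed $q<p$ when $s\le1$ and a fixed $q>p$ when $s>1$. The right-hand side is then $\lesssim s^{-p}|G|$. So $T$ is of restricted weak type $(p,p)$ for every $p$, and we interpolate.
\end{proof}

The next lemma is a variant of the inequality of \cite{CWW} in which one term may be omitted, and the omitted term may depend on the point.

\begin{lemma}\label{lem:CWW}
Let $K$ be an interval and $\ic J$ a finite set of integers. Let $b_j\geq1/(2|K|)$ for $j\in\ic J$, with $b_j\le b_i/2$ when $i<j$. Let $g_j$ be bounded functions on $\R$ with spectrum in $\{|\eta|\sim b_j\}$, and put $g_j^*=|g_j|*\chi_{1/b_j}$.

For any $\tau>0$ and $t\geq1$ there is a set $E\subset K$, with $|E|\lesssim e^{-t}|K|$, that has the following property. If $y\in K\setminus E$, and $\ic U$ is obtained from a set $\{j\in\ic J:j\geq j_0\}$ by deleting at most one element, then
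\[
\sum_{j\in\ic U}g_j^*(y)^2\le\tau^2\quad\Longrightarrow\quad\Big|\sum_{j\in\ic U}g_j(y)\Big|\lesssim t^{1/2}\tau.
\]
\end{lemma}

\begin{proof}
Define $m_j$ by $2^{m_j}\le1/b_j<2^{m_j+1}$. These integers are strictly increasing, and $2^{m_j}\le2|K|$. Let $G_j$ be the primitive of $g_j$ that has the same spectrum. Reproducing formulas give
\[
b_j|G_j(y')|+|g_j(y')|+b_j^{-1}|g_j'(y')|\lesssim g_j^*(y)\qquad\text{for }|y-y'|\le1/b_j.
\]
Write $1=\gamma_j^0+\gamma_j^1$, where $\gamma_j^\iota$ is smooth at scale $2^{m_j}$ and vanishes at the endpoints of the intervals of $\ic D^\iota$ of that length. Then $g_j=\sum_\iota(G_j\gamma_j^\iota)'$, and it is enough to treat one value of $\iota$.

Let $\E_m$ denote averaging over the intervals of $\ic D^\iota$ of length $2^m$. Since $\E_{m_j}(G_j\gamma^\iota_j)'=0$, we have
\[
(G_j\gamma_j^\iota)'=\sum_{s\geq0}\delta_{j,s},\qquad\delta_{j,s}=(\E_{m_j-s-1}-\E_{m_j-s})(G_j\gamma_j^\iota)',\qquad|\delta_{j,s}|\le C2^{-s}g_j^*.
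\]
Put $\tau_s=C2^{-s}\tau$ and $\tilde\delta_{j,s}=\delta_{j,s}\one_{\{|\delta_{j,s}|\le\tau_s\}}$. The modulus $|\delta_{j,s}|$ is constant on the intervals of length $2^{m_j-s}$. Thus, for fixed $s$ and decreasing $j$, the functions $\tilde\delta_{j,s}$ are still dyadic martingale differences.

Cover $K$ by two intervals of $\ic D^\iota$ whose length is between $2|K|$ and $4|K|$. On each of them we apply the exponential inequality for dyadic martingales \cite{CWW}. It says that the set where some partial sum exceeds $r\tau_s$, while the square function of that partial sum is at most $2\tau_s$, has relative measure $\lesssim e^{-cr^2}$. Take $r=((t+s)/c)^{1/2}$, and let $E$ be the part of $K$ covered by these sets, $s\ge0$.

If $y$ and $\ic U$ are as in the statement, then $\tilde\delta_{j,s}(y)=\delta_{j,s}(y)$ for $j\in\ic U$. For the deleted index we have $|\tilde\delta_{j,s}(y)|\le\tau_s$. Hence $\sum_{j\geq j_0}|\tilde\delta_{j,s}(y)|^2\le2\tau_s^2$, and consequently $|\sum_{j\in\ic U}\delta_{j,s}(y)|\lesssim(t+s)^{1/2}\tau_s$. It remains to sum in $s$.
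\end{proof}

\subsection{The induction}
We will prove the following for $d=0,\dots,D$.

\begin{induction}[$\ic P(d)$]\leavevmode
\begin{itemize}
\item[i)] For every $1<p<\infty$,
\[
\Big\|\Big(\sum_m\sum_{\Gamma\in\ic A_d}(T_{\Gamma,m}f)^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p.
\]
\item[ii)] There are constants $A\geq2$ and $C$ such that, for all $\Gamma\in\ic A_d$ and $f\in L^2$, the family $(S_\lambda f_\Gamma)_{\lambda\in\Lambda}$ is localized along the directions in $\overline\Gamma$, with constants $(A,C\|f\|_2)$.
\end{itemize}
\end{induction}

Theorem \ref{thm:main} requires only part i) of $\ic P(D)$, but the induction could not proceed without part ii).

\section{Estimates for Localized Carleson Operators}\label{sec:localized}

\begin{proposition}\label{prop:criterion}
Let $G\in L^2(\R^2)$ majorize the $3$-variation of $(u_\lambda)_{\lambda\in\Lambda}$. Assume that every difference $h=u_{\lambda'}-u_\lambda$ satisfies
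\begin{equation}\label{eq:holder}
|h(z)|\le|h(z+tv_\alpha)|+|t(\lambda'-\lambda)|^{1/2}\big(G(z)+G(z+tv_\alpha)\big)\quad\text{when }|t(\lambda'-\lambda)|\le1.
\end{equation}
Then $(u_\lambda)$ is localized along the direction $\alpha$, with constants $(5,C\|G\|_2)$.
\end{proposition}

\begin{proof}
We work on one line with direction $v_\alpha$ and call the coordinate on it $x$. Let $\ic Q_k$ consist of the dyadic intervals of length $2^k$. For each $\tau\in2^\Z$ we run the selection procedure with the following test. The tile $(I,c)$ is selected if there is a set of points $x\in I$, of measure at least $\epsilon^2|I|/72$, at which $G(x)\le2\tau/\epsilon$ and the oscillation of $\lambda\mapsto u_\lambda(x)$ over the window exceeds $\tau/2$.

By \eqref{eq:overlap}, a given point has these two properties for at most $2(4/\epsilon)^3$ selected tiles. It has them for none unless $G(x)>\tau/2$. So the selected collection $\ic C_\tau$ satisfies
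\[
\sum_{(I,c)\in\ic C_\tau}|I|\lesssim\epsilon^{-5}|\{x:G(x)>\tau/2\}|.
\]
Define on each line
\[
\mu_c(x)=\sum_{\tau}4\tau^2\sum_{I:\,(I,c)\in\ic C_\tau}\Big(1+\frac{\dist(x,I)}{L_c}\Big)^{-2},\qquad e=2\epsilon\max(G,M_\alpha G).
\]
Then $\mu$ is a size with direction $\alpha$. Integrating over the lines gives $\|\mu\|\lesssim\epsilon^{-5}\|G\|_2^2$, and clearly $\|e\|_2\lesssim\epsilon\|G\|_2$.

Suppose that $h=u_{\lambda'}-u_\lambda$ satisfies $|h(x)|>e(x)$, and choose $\tau$ with $\tau<|h(x)|\le2\tau$. It suffices to show that $\ic C_\tau$ has a cut at $x$ between $\lambda$ and $\lambda'$. Assume that it has none. Let $\omega_c$ be the smallest dyadic interval containing $\lambda$ and $\lambda'$, and let $(I,c)$ be the tile with $x\in I$. Its window contains both $\lambda$ and $\lambda'$.

Take an interval $I'$ with $x\in I'\subset I$ and $|I'|=\epsilon^2|I|/36$. Both $G(x)$ and $M_\alpha G(x)$ are less than $\tau/\epsilon$, so $G\le2\tau/\epsilon$ on at least half of $I'$. At those points \eqref{eq:holder} gives $|h|>\tau-(\epsilon/6)(3\tau/\epsilon)=\tau/2$. Hence $(I,c)$ was selected. Since $c$ lies between $\lambda$ and $\lambda'$, this is a contradiction.
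\end{proof}

\subsection{Check $\ic P(0)$}
Let $\Gamma$ be a side with midpoint $\alpha$. By \eqref{eq:gauge}, $S_\lambda f_{\Gamma,m}$ is a one-dimensional partial Fourier integral of $f_{\Gamma,m}$ in the direction $v_\alpha$. Part i) therefore follows from Lemma \ref{lem:vv} and \eqref{eq:LP}.

For part ii), Theorem \ref{thm:1D} shows that the $3$-variation $V$ of $(S_\lambda f_\Gamma)$ has $\|V\|_2\lesssim\|f\|_2$. On each line with direction $v_\alpha$, the difference $h=(S_{\lambda'}-S_\lambda)f_\Gamma$ has spectrum in an interval of length $|\lambda'-\lambda|$, and $|h|\le V$. After a modulation, the derivative of $h$ along the line is therefore $O(|\lambda'-\lambda|M_\alpha V(z))$ within distance $1/|\lambda'-\lambda|$ of $z$. Proposition \ref{prop:criterion} applies with $G=V+CM_\alpha V$.

\subsection{A parabolic Carleson operator}\label{sec:parabolic}
From here until the end of Section \ref{sec:step} we assume $\ic P(d)$, and we fix $\Gamma\in\ic A_{d+1}$ which is not a side. We choose orthonormal coordinates in which $\Gamma=(0,b_1)$, with children $\Gamma_j=(b_{j+1},b_j)$. Recall that $b_1\le1/2$. The directions of both axes belong to $\Theta$.

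We compare $S_\lambda$ with the operator $H_\lambda$ whose multiplier is $\Phi((\lambda-\xi)/\eta^2)$, where
\[
\Phi(s)=\frac12+\frac1\pi\Big(2\arctan s-\arctan\frac s2\Big),\qquad\Phi'(s)=\frac{6}{\pi(1+s^2)(4+s^2)}.
\]
The function $\Phi$ increases from $0$ to $1$. The operator $H^*g=\max_{\lambda\in\Lambda}|H_\lambda g|$ is an anisotropic Carleson operator of the kind studied by Roos \cite{Roos}. This particular choice of $\Phi$ allows us to reduce it to one dimension, by a method of rotations along random curves.

\begin{proposition}\label{prop:H}
The operators $H^*$, for all $\Gamma$, and their conjugates by dilations satisfy uniform weighted bounds. Moreover, $(H_\lambda f_\Gamma)_{\lambda\in\Lambda}$ is localized along the direction $0$, with constants $(5,C\|f\|_2)$.
\end{proposition}

\begin{proof}
For $r\in\{1,2\}$, let $(X_t)_{t\in\R}$ be a two-sided Brownian motion, normalized so that $\E e^{2\pi i\eta(X_t-X_s)}=e^{-2\pi r\eta^2|t-s|}$. The map $U_Xg(x,y)=g(x,y+X_x)$ is induced by a measure preserving transformation. If $R$ is convolution in $x$ with a kernel $k\in L^2(\R)$, then
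\[
\E\,U_X^{-1}RU_Xg(x,y)=\int k(t)\,\E\, g(x-t,y+X_{x-t}-X_x)\,dt.
\]
This operator has multiplier $\int k(t)e^{-2\pi i\xi t}e^{-2\pi r\eta^2|t|}dt$, which is the Poisson integral of $\hat k$ at height $r\eta^2$. Take $R=C_\lambda-C_{\lambda'}$, acting in $x$, and let $\lambda'\to-\infty$. We find that $\E\,U_X^{-1}C_\lambda U_X$ has multiplier $\frac12+\frac1\pi\arctan\frac{\lambda-\xi}{r\eta^2}$, and $H_\lambda$ is a linear combination of these two operators. By Theorem \ref{thm:1D} and Minkowski's inequality, $H^*$ is bounded on $L^q$ for all $1<q<\infty$, and the $3$-variation $V$ of $(H_\lambda f_\Gamma)$ has $\|V\|_2\lesssim\|f\|_2$.

The weighted bounds follow by the usual sharp function argument (compare \cite{GMS}). The multiplier $\Phi(-\xi/\eta^2)$ is smooth away from the origin and invariant under $(\xi,\eta)\mapsto(s^2\xi,s\eta)$. So $H_0$ is a Calder\'on--Zygmund operator for the parabolic metric, and $|H_\lambda g|=|H_0(e^{-2\pi i\lambda x}g)|$. Given a parabolic ball, we use the $L^q$ bound on the part of $g$ near it, and the regularity of the kernel of $H_0$ on the rest. This gives $(H^*g)^\#\lesssim(M|g|^q)^{1/q}$ for every $q>1$, where the sharp and maximal functions are parabolic. By the Fefferman--Stein inequality, $H^*$ is bounded on $L^2(U)$ for parabolic $A_2$ weights. The weights under consideration are uniformly $A_2$ on horizontal and vertical lines, as are their dilates, so they are parabolic $A_2$ weights.

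It remains to verify \eqref{eq:holder} for $h=(H_{\lambda'}-H_\lambda)f_\Gamma$. Let $\ell=\lambda'-\lambda>0$, $0<|t|\le1/\ell$ and $R=(\ell/|t|)^{1/2}\geq\ell$. Take $\vartheta\in C_c^\infty(\R^2)$ equal to $1$ on $[-2,2]^2$, and put $\vartheta_R(\zeta)=\vartheta((\xi-\lambda)/R,\eta/\sqrt R)$. Define $h_0$ by $\hat h_0=\vartheta_R\hat h$, and let $M_{str}$ be the strong maximal operator. Since $|h|\le V$ and $R|t|\le1$,
\[
\big||h_0(z)|-|h_0(z+tv_0)|\big|\lesssim R|t|\,M_{str}V(z).
\]
The multiplier of $H_{\lambda'}-H_\lambda$ is $\int_\lambda^{\lambda'}m(\xi-s,\eta)\,ds$, where
\[
m(\xi,\eta)=\frac{6\eta^6}{\pi(\eta^4+\xi^2)(4\eta^4+\xi^2)}.
\]
For $R'\geq R$, its product with $\vartheta_{2R'}-\vartheta_{R'}$ is $\ell/R'$ times a bump function adapted to a rectangle of dimensions $R'\times\sqrt{R'}$. Summing over $R'=2^iR$, $i\ge0$, we get $|h-h_0|\lesssim(\ell/R)M_{str}f_\Gamma$. As $R|t|=\ell/R=(\ell|t|)^{1/2}$, inequality \eqref{eq:holder} holds with $G=V+CM_{str}V+CM_{str}f_\Gamma$.
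\end{proof}

\subsection{The differences}
We now write
\begin{equation}\label{eq:split}
S_\lambda f_\Gamma=H_\lambda f_\Gamma+\sum_jw_j(\lambda),\qquad w_j(\lambda)=(S_\lambda-H_\lambda)f_{\Gamma_j}.
\end{equation}
The sum is finite, and $w_j(\lambda)$ has spectrum in $\{|\eta|\sim b_j\}$. What we gain from the subtraction is that, on long intervals, sizes control $w_j$ itself as well as its increments.

\begin{proposition}\label{prop:w}
Let $A$ be as in $\ic P(d)$. For every $0<\epsilon\le1$ there are sizes $\mu_j$ with directions in $\overline{\Gamma_j}$ and functions $e_j$ such that
\[
\sum_j\|\mu_j\|\lesssim\epsilon^{-A}\|f\|_2^2,\qquad\sum_j\|e_j\|_2^2\lesssim\epsilon^2\|f\|_2^2,
\]
and such that, for $\lambda,\lambda'\in\Lambda$ and open intervals $J\subset(1,2)$,
\begin{align}
|w_j(\lambda)-w_j(\lambda')|^2&\le\mu_j((\lambda,\lambda'),\cdot)+e_j^2&&\text{if }\lambda<\lambda',\label{eq:w1}\\
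|w_j(\lambda)|^2&\le\mu_j(J,\cdot)&&\text{if }\lambda\in J\text{ and }|J|>b_j^2.\label{eq:w2}
\end{align}
\end{proposition}

\begin{proof}
By orthogonality we may fix $j$ and assume that $\hat f$ is supported in the sector over $\Gamma_j$. Write $b=b_j$ and $g=f_{\Gamma_j}$. On the spectrum of $g$, the three quantities $\rho(\zeta)$, $\xi$ and $v_b\cdot\zeta$ are all equal to $|\zeta|+O(b^2)$.

For $l\in\Z$, let $g_l$ be the part of $g$ with spectrum in $\{b^2l<\rho\le b^2(l+1)\}$, and put
\[
G_l=\max_{\lambda\in\Lambda}\,(1+|b^{-2}\lambda-l|)^2\,|(S_\lambda-H_\lambda)g_l|.
\]
Write $\lambda=b^2(l+s)$. Then $S_\lambda g_l=0$ for $s\le0$ and $S_\lambda g_l=g_l$ for $s\geq1$. These are the limits of $H_\lambda g_l$ as $s\to-\infty$ and $s\to+\infty$, respectively. Hence
\[
G_l\lesssim\max_{\lambda\in\Lambda}|S_\lambda g_l|+\int_\R(1+|s|)^2\,|\partial_sH_{b^2(l+s)}g_l|\,ds.
\]
On the spectrum of $g_l$, the multiplier of $\partial_sH_{b^2(l+s)}$ is $O((1+|s|)^{-4})$. Plancherel's theorem and part i) of $\ic P(d)$, applied to the corresponding pieces of $f$, give $\sum_l\|G_l\|_2^2\lesssim\|f\|_2^2$.

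Let $L=4/(\epsilon b^2)$. In the direction $v_b$, the spectrum of $g_l$ lies in an interval of length $O(b^2)$. Therefore $G_l^2\lesssim G_l^2*_b\chi_{b^{-2}}\lesssim\epsilon^{-1}G_l^2*_b\chi_L$. Let $\ic N$ be the set of nodes with $L_c\le L$, and define
\[
\nu_c=C\epsilon^{-1}\one_{\ic N}(c)\sum_l(1+|b^{-2}c-l|)^{-2}\,G_l^2*_b\chi_L.
\]
This is a size with direction $b$. The set $\ic N$ consists of the multiples in $(1,2)$ of a power of two lying between $\epsilon b^2/8$ and $b^2/4$. It follows that $\|\nu\|\lesssim\epsilon^{-2}\|f\|_2^2$. If $C$ is large, the Cauchy--Schwarz inequality gives
\[
4|w_j(\lambda)|^2\le\nu_c\qquad\text{whenever }c\in\ic N\text{ and }|c-\lambda|\le b^2.
\]
With $\nu$ in place of $\mu_j$, this proves \eqref{eq:w2}. It also proves \eqref{eq:w1} when $(\lambda,\lambda')$ meets $\ic N$.

Suppose now that $(\lambda,\lambda')$ misses $\ic N$. Then $\ic N$ is not the set of all nodes, so its spacing is less than $1/L$, and $\lambda'-\lambda\le\epsilon b^2$. Consequently
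\[
|(H_\lambda-H_{\lambda'})g|\le\epsilon\sup_{s\in\R}|\partial_sH_{b^2s}g|.
\]
By Sobolev's inequality in $s$ and Plancherel's theorem, the right-hand side has $L^2$ norm $\lesssim\epsilon\|f\|_2$. The increment $(S_\lambda-S_{\lambda'})g$ is estimated by part ii) of $\ic P(d)$. We obtain $\mu_j$ and $e_j$ by adding the sizes and the error terms, and multiplying by a constant.
\end{proof}

\section{The Stopping Time}\label{sec:stopping}

By \eqref{eq:ratio}, the indices in \eqref{eq:split} can be divided into $O(1)$ finite sets $\ic J$ such that
\begin{equation}\label{eq:sep}
b_j\le b_{i+1}/2\qquad\text{for }i<j\text{ in }\ic J.
\end{equation}
We fix one such set, and all indices $i,j$ will range over it.

For $\iota\in\{0,1\}$, let $\ic Q_k^\iota$ consist of the parabolic rectangles $I\times K$ with
\[
I\in\ic D^0,\quad|I|=2^k,\qquad K\in\ic D^\iota,\quad|K|=2^{\lfloor k/2\rfloor}.
\]
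We denote by $\E_k^\iota$ the operator of averaging over these rectangles. Tiles may now come from either of the two families.

\begin{proposition}\label{prop:stop}
Let $\mu_j$ be sizes with directions in $\overline{\Gamma_j}$, and let $\mu=\sum_j\mu_j$. Assume that each one-directional summand $\beta$ of $\mu_j$ satisfies
\begin{equation}\label{eq:vert}
\beta_c(x,y+t)\le(1+b_j|t|)^2\beta_c(x,y).
\end{equation}
For any $0<\delta,\tau<1$ there are a collection $\ic C$ of tiles and a set $E\subset\R^2$ with
\[
\sum_{(Q,c)\in\ic C}|Q|\lesssim\delta^{-1}\|\mu\|,\qquad|E|\lesssim\delta^{1/2}\tau^{-2}\|\mu\|,
\]
such that for every $z\notin E$ and every cell $J$ at $z$ there is an index $j_*$ for which
\[
\sum_{j\neq j_*}\mu_j(J,z)\le2\tau.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: selection of the tiles.} We run the selection procedure separately for $\iota=0$ and $\iota=1$. A tile $(Q,c)$ with window $J$ is selected if the average of $\mu(J,\cdot)$ over $Q$ exceeds $\delta$. By \eqref{eq:overlap}, each of the two collections satisfies $\delta\sum|Q|\le2\|\mu\|$. Let $\ic C$ be their union.

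For two nodes $c,c'$, possibly equal, let $2^{-k(c,c')}$ be the length of the smallest open dyadic interval containing both. Note that $2^{k(c,c')}\le\min(L_c,L_{c'})$. We write $c\sim_zc'$ if $c$ and $c'$ lie in the same cell at $z$, and we put
\[
X_c(z)=\sum_{c'\sim_zc}\ \sum_{\iota=0,1}\E^\iota_{k(c,c')}\mu_{c'}(z).
\]
We claim that
\begin{equation}\label{eq:pairs}
\int\sum_c\mu_cX_c\le4\delta\|\mu\|.
\end{equation}
Additional cuts only decrease the sum. So we may fix $\iota$, use only the cuts of that family, and prove the bound $2\delta\|\mu\|$. We drop $\iota$ from the notation.

Let $\phi(t)=t^2$ for $0\le t\le\delta$, and $\phi(t)=2\delta t-\delta^2$ for $t\geq\delta$. This function is convex. Define
\[
B_k=\int\sum_{|\omega|=2^{-k}}\ \sum_J\phi\big(\E_k[\mu(J,\cdot)](z)\big)\,dz,
\]
where $J$ runs over the components of $\omega$ that remain after the cuts at $z$ are removed. These components do not change as $z$ varies in a rectangle of $\ic Q_k$. We have $B_{k_*}=0$ and $B_0\le2\delta\|\mu\|$.

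Let us compare $B_k$ with $B_{k+1}$. By Jensen's inequality, replacing $\E_{k+1}$ by $\E_k$ in $B_{k+1}$ does not decrease it. Now consider a tile $(Q,c_0)$ with $Q\in\ic Q_k$. If it is selected, the components of $\omega_{c_0}$ are just those of its two halves. If it is not, the two components $J^-$ and $J^+$ adjacent to $c_0$ merge into the window $J$. Denote by $m$ the average of the measure $\mu(\cdot,z)$ over $Q$. In this second case $m(J)\le\delta$, so the merging adds exactly
\[
|Q|\big(m(J)^2-m(J^-)^2-m(J^+)^2\big)=\sum_{c,c'}\int_Q\mu_c\,\E_k\mu_{c'}.
\]
The last sum is over the ordered pairs that lie in a common cell and for which $\omega_{c_0}$ is the smallest dyadic interval containing both. There are no such pairs when the tile is selected. Summing over all tiles and telescoping in $k$, we obtain \eqref{eq:pairs}.

\medskip
\emph{Step 2: transversality.} Let $i<j$, and let $\theta$ be the slope of a direction in $\overline{\Gamma_j}$. Let $z_0=(x_0,y_0)$, and let $I\ni x_0$ be dyadic, of length $2^k$, with $1\le2^k\le L_c$. We claim that
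\begin{equation}\label{eq:trans}
\frac1{|I|}\int_I\mu_{i,c}\big(x,y_0+\theta(x-x_0)\big)\,dx\lesssim\E_k^0\mu_{i,c}(z_0)+\E_k^1\mu_{i,c}(z_0).
\end{equation}
It suffices to prove this for one summand $\beta=\beta_c$ of $\mu_{i,c}$, whose direction has slope $\theta'$. By \eqref{eq:ratio} and \eqref{eq:sep}, we have $\kappa b_i\le\theta'\le1$ and $0\le\theta\le\theta'/2$.

Moving along the direction of $\beta$ and using \eqref{eq:slow}, we get
\[
\beta\big(x,y_0+\theta(x-x_0)\big)\lesssim\beta\big(x_0+(1-\theta/\theta')(x-x_0),y_0\big),\qquad x\in I.
\]
Since $1/2\le1-\theta/\theta'\le1$, the average of $\beta$ along the tilted segment is $\lesssim|I|^{-1}\int_I\beta(x,y_0)\,dx$.

Put $h=2^{\lfloor k/2\rfloor}$. For at least one $\iota$, the rectangle $Q\in\ic Q_k^\iota$ that contains $z_0$ also contains $I\times(y_0-h/6,y_0+h/6)$. If $b_ih\le1$, then \eqref{eq:vert} bounds the horizontal average by a multiple of the average over $Q$. If $b_ih>1$, then $\theta'|I|\geq\kappa h$. For $0<t<\kappa h/6$, inequality \eqref{eq:slow} then gives
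\[
\beta(x,y_0)\lesssim\beta(x\pm t/\theta',y_0\pm t).
\]
We use the upper signs on the left half of $I$ and the lower signs on the right half, so that the points on the right-hand side stay in $Q$. Averaging in $x$ and $t$ finishes the proof of \eqref{eq:trans}.

\medskip
\emph{Step 3: summation along a segment.} Define
\[
Y_{j,c}(z)=\sum_{i<j}\ \sum_{c'\sim_zc}\mu_{i,c'}(z).
\]
We claim that for every $\gamma>0$
\begin{equation}\label{eq:lenglart}
\int\mu_{j,c}\,Y_{j,c}\,\one_{\{X_c\le\gamma\}}\lesssim\gamma\int\mu_{j,c}.
\end{equation}
We may replace $\mu_{j,c}$ by one of its summands, with slope $\theta$. By \eqref{eq:slow}, this summand is comparable to a constant on every segment $z(x)=(x,y_1+\theta x)$, $x\in I_0$, where $I_0$ is dyadic of length $L_c$. So it is enough to show that
\begin{equation}\label{eq:segment}
\int_{I_0}Y_{j,c}(z(x))\,\one_{\{X_c(z(x))\le\gamma\}}\,dx\lesssim\gamma|I_0|.
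\end{equation}

We treat the nodes $c'\geq c$; those with $c'\le c$ are handled in the same way. List them as $c=c_0<c_1<\cdots$. Let $\Sigma_l$ be the $\sigma$-algebra on $I_0$ generated by the dyadic intervals of length $2^{k(c,c_l)}$. These $\sigma$-algebras increase with $l$. Put
\[
a_l(x)=\sum_{i<j}\mu_{i,c_l}(z(x)),\qquad\tilde a_l=\E(a_l\mid\Sigma_l).
\]
If $c_l\sim_{z(x)}c$, then $c_0,\dots,c_l$ all lie in one cell. If in addition $X_c(z(x))\le\gamma$, then \eqref{eq:trans} gives $\tilde a_0(x)+\dots+\tilde a_l(x)\le C\gamma$. This last condition is $\Sigma_l$-measurable. The contribution to \eqref{eq:segment} is therefore at most
\[
\int_{I_0}\sum_la_l\one_{\{\tilde a_0+\dots+\tilde a_l\le C\gamma\}}=\int_{I_0}\sum_l\tilde a_l\one_{\{\tilde a_0+\dots+\tilde a_l\le C\gamma\}}\le C\gamma|I_0|.
\]

\medskip
\emph{Step 4: the exceptional set.} Let $Z=\sum_{j,c}\mu_{j,c}\min(1,Y_{j,c})$ and $\gamma=\delta^{1/2}$. We use \eqref{eq:lenglart} where $X_c\le\gamma$ and \eqref{eq:pairs} where $X_c>\gamma$, and we get
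\[
\int Z\lesssim(\gamma+\delta/\gamma)\|\mu\|\lesssim\delta^{1/2}\|\mu\|.
\]
Set $E=\{Z>\tau^2\}$. Let $z\notin E$, let $J$ be a cell at $z$, and write $m_j=\mu_j(J,z)$. Then
\[
\sum_jm_j\min\Big(1,\sum_{i<j}m_i\Big)\le\tau^2.
\]
If $\sum_jm_j\le\tau$, any $j_*$ will do. Otherwise, let $j_*$ be the first index with $\sum_{i\le j_*}m_i>\tau$. Then $\sum_{j<j_*}m_j\le\tau$, and the last display gives $\sum_{j>j_*}m_j\le\tau$.
\end{proof}

\section{Summing over the Directions}\label{sec:summing}

The following estimate replaces the domination of a Littlewood--Paley sum by its square function.

\begin{proposition}\label{prop:chain}
Let $F(\lambda)=\sum_{j\in\ic J}w_j(\lambda)$. There is a constant $A_1$ with the following property. For every integer $n_0\geq1$ there are a set $E$ and a size $\nu$ with directions in $\overline\Gamma$ such that
\[
|E|\lesssim2^{-n_0}\|f\|_2^2,\qquad\|\nu\|\lesssim2^{A_1n_0}\|f\|_2^2,
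\]
and such that at every $z\notin E$:
\begin{itemize}
\item[a)] if $\sum_j\big(M_{\pi/2}\max_{\lambda\in\Lambda}|w_j(\lambda)|\big)^2\le1$, then $\max_{\lambda\in\Lambda}|F(\lambda)|\lesssim n_0$;
\item[b)] if $\lambda<\lambda'$ in $\Lambda$ and $\nu((\lambda,\lambda'),z)<1$, then $|F(\lambda)-F(\lambda')|\lesssim1$.
\end{itemize}
\end{proposition}

\begin{proof}
If $g$ is a linear combination of the functions $w_j(\lambda)$, with $j$ fixed, we write $g^*=|g|*_{\pi/2}\chi_{1/b_j}$. Since $g$ has spectrum in $\{|\eta|\sim b_j\}$,
\begin{equation}\label{eq:star}
|g|\lesssim g^*\lesssim M_{\pi/2}g,\qquad(g^*)^2\le2|g|^2*_{\pi/2}\chi_{1/b_j}.
\end{equation}
For an open interval $J$, let $o_j(J,z)$ be the largest of the numbers $(w_j(\lambda)-w_j(\lambda'))^*(z)$ and $\one_{\{|J|>b_j^2\}}w_j(\lambda)^*(z)$, as $\lambda,\lambda'$ range over $J\cap\Lambda$. This quantity increases with $J$.

\medskip
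\emph{Step 1: a sequence of partitions.} For each $n\geq n_0$, apply Proposition \ref{prop:w} with $\epsilon=4^{-n}$. Convolve $\mu_j$ and $e_j^2$ vertically with $\chi_{1/b_j}$, and call the results $\mu_j^n$ and $(e_j^n)^2$. The convolution preserves \eqref{eq:slow}, it ensures \eqref{eq:vert}, and it doubles the integrals. By \eqref{eq:star},
\[
o_j(J,z)^2\le2\mu_j^n(J,z)+2e_j^n(z)^2.
\]
Next apply Proposition \ref{prop:stop} to the sizes $\mu_j^n$, with $\tau=4^{-n}$ and $\delta=2^{-(4A+10)n}$. Let $\ic C_n$ be the union of the collections obtained at the stages $n_0,\dots,n$. With $A_1=6A+10$, its counting function $N_n=\sum_{(Q,c)\in\ic C_n}\one_Q$ satisfies
\begin{equation}\label{eq:count}
\|N_n\|_1\lesssim2^{A_1n}\|f\|_2^2.
\end{equation}

For each $n$ we put into $E$ the exceptional set of Proposition \ref{prop:stop}, the set where $\sum_j(e_j^n)^2>4^{-n}$, and the set where $N_n>2^{(A_1+1)n}$. Each has measure $\lesssim2^{-n}\|f\|_2^2$. Outside these sets, every cell $J$ of $\ic C_n$ at $z$ has an index $j_*$, depending on $n$, $J$ and $z$, such that
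\begin{equation}\label{eq:small}
\sum_{j\neq j_*}o_j(J,z)^2\lesssim4^{-n}.
\end{equation}

\medskip
\emph{Step 2: approximation on a cell.} A node $c$ has two neighbors $c^\pm=c\pm2^{-k_*-1}$ in $\Lambda$. Put
\[
\ic J_c=\{j:b_j^2\geq|\omega_c|/2\}.
\]
If $(I\times K,c)$ is a tile, then $b_j|K|\geq1/2$ for all $j\in\ic J_c$.

Let $J\neq(1,2)$ be a cell at $z$. Among its endpoints that are cuts, choose one, $c$, with $|\omega_c|$ smallest. Both endpoints of $J$ are multiples of $|\omega_c|/2$, so $|J|\geq|\omega_c|/2$. With the sign for which $c^\pm\in J$, define
\[
w_j[J]=w_j(c^\pm)\quad\text{if }j\in\ic J_c,\qquad w_j[J]=0\quad\text{otherwise.}
\]
If $J=(1,2)$, put $w_j[J]=0$ for all $j$. Whenever we have set $w_j[J]=0$, we have $|J|>b_j^2$. Hence in all cases
\begin{equation}\label{eq:approx}
(w_j(\lambda)-w_j[J])^*(z)\le o_j(J,z)\qquad\text{for }\lambda\in J\cap\Lambda.
\end{equation}

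\medskip
\emph{Step 3: more exceptional sets.} Call a pair of tiles $(Q,c),(Q',c')\in\ic C_n$, possibly equal, \emph{relevant} if $L_c\le L_{c'}$ and $N_n\le2^{(A_1+1)n}$ at some point of $Q\cap Q'$. The rectangles of the same dimensions in the other family divide $Q$ into two parts. Each part is either contained in $Q'$ or disjoint from it. So each tile is the first member of at most $2\cdot2^{(A_1+1)n}$ relevant pairs.

Put $t=(2A_1+2)n$, and let $C_0$ be a large constant. We apply Lemma \ref{lem:CWW} on every vertical section of $Q$, with all choices of signs, to the following sequences indexed by $j\in\ic J_c$:
\begin{itemize}
\item[-] $w_j(c^\pm)$, for each $(Q,c)\in\ic C_n$, once with $\tau=C_02^{-n}$ and once with $\tau=C_0$;
\item[-] $w_j(c^\pm)-w_j(c'^\pm)$, for each relevant pair, with $\tau=C_02^{-n}$.
\end{itemize}
By \eqref{eq:count}, the resulting exceptional sets have total measure
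\[
\lesssim e^{-t}2^{(2A_1+1)n}\|f\|_2^2\le2^{-n}\|f\|_2^2.
\]
We add them to $E$, for all $n\geq n_0$. This completes the definition of $E$.

\medskip
\emph{Step 4: chaining.} Fix $z\notin E$ and $\lambda\in\Lambda$. All functions below are evaluated at $z$. Let $J_n$ be the cell of $\ic C_n$ that contains $\lambda$, so that $J_{n+1}\subset J_n$. Let $j_n$ be its index in \eqref{eq:small}, and put $g_j=w_j[J_{n+1}]-w_j[J_n]$. By \eqref{eq:small} and \eqref{eq:approx}, we have $\sum_{j\neq j_n}(g_j^*)^2\lesssim4^{-n}$. We claim that
\begin{equation}\label{eq:link}
\Big|\sum_{j\neq j_n}g_j\Big|\lesssim n2^{-n}.
\end{equation}
Indeed, the endpoints chosen for $J_n$ and $J_{n+1}$ come, in some order, from a relevant pair $(Q,c),(Q',c')$ in $\ic C_{n+1}$ with $z\in Q\cap Q'$. In particular $\ic J_c\subset\ic J_{c'}$. Up to a common sign, $g_j$ equals $w_j(c'^\pm)-w_j(c^\pm)$ on $\ic J_c$, it equals $w_j(c'^\pm)$ on $\ic J_{c'}\setminus\ic J_c$, and it vanishes elsewhere. The set $\ic J_{c'}\setminus\ic J_c$ is a final segment of $\ic J_{c'}$. Thus both sums are covered by Step 3, if $C_0$ is large enough. When $J_n=(1,2)$, at most the second sum is present. This proves \eqref{eq:link}.

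Now consider the remainders
\[
R_n=\sum_{j\neq j_n}\big(w_j(\lambda)-w_j[J_n]\big).
\]
They tend to $0$, because $\ic J$ is finite. If $j_{n+1}=j_n$, then $R_n-R_{n+1}$ is the sum in \eqref{eq:link}. Otherwise there are two more terms $\pm(w_j(\lambda)-w_j[J_{n+1}])$, for $j=j_n$ and $j=j_{n+1}$. By \eqref{eq:star} and \eqref{eq:approx}, they are bounded by a multiple of
\[
o_{j_n}(J_{n+1},z)+o_{j_{n+1}}(J_n,z).
\]
This is $\lesssim2^{-n}$, by \eqref{eq:small} at the stages $n+1$ and $n$. Summing in $n$ gives $|R_{n_0}|\lesssim1$. In other words, with $J=J_{n_0}$ and $j_*=j_{n_0}$,
\begin{equation}\label{eq:structure}
F(\lambda)=w_{j_*}(\lambda)+\sum_{j\neq j_*}w_j[J]+O(1).
\end{equation}

Under the hypothesis of a), the first term in \eqref{eq:structure} is $O(1)$. The second is $O(n_0)$, by \eqref{eq:star} and Step 3 with $\tau=C_0$. This proves a).

For b), define
\[
\nu_c(x,y)=\sum_j\mu_{j,c}^{n_0}(x,y)+\sum_{(I\times K,c)\in\ic C_{n_0}}\Big(1+\frac{\dist(x,I)}{L_c}\Big)^{-2}\one_K(y).
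\]
The second sum is a size with direction $0$, and the bound for $\|\nu\|$ follows from \eqref{eq:count}. If $\nu((\lambda,\lambda'),z)<1$, then $\lambda$ and $\lambda'$ lie in the same cell $J$ of $\ic C_{n_0}$. The index $j_*$ and the middle term of \eqref{eq:structure} are then the same for both. Finally, \eqref{eq:w1} and \eqref{eq:star} give
\[
|w_{j_*}(\lambda)-w_{j_*}(\lambda')|^2\lesssim\mu_{j_*}^{n_0}((\lambda,\lambda'),z)+e_{j_*}^{n_0}(z)^2\lesssim1.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Check $\ic P(d)\Rightarrow\ic P(d+1)$}\label{sec:step}
For $\Gamma$ as in Section \ref{sec:parabolic}, define the sublinear operator
\[
W_\Gamma f=H^*f_\Gamma+\Big(\sum_j\big(M_{\pi/2}[T_{\Gamma_j}f+H^*f_{\Gamma_j}]\big)^2\Big)^{1/2},
\]
where the sum is over all the children of $\Gamma$. Let $W_{\Gamma,m}$ be its conjugate by the dilation that turns $T_\Gamma$ into $T_{\Gamma,m}$. If $\Gamma\in\ic A_{d+1}$ is a side, then it also belongs to $\ic A_d$, and we put $W_{\Gamma,m}=T_{\Gamma,m}$. Part i) of $\ic P(d)$, together with Lemma \ref{lem:vv}, Proposition \ref{prop:H} and \eqref{eq:LP}, shows that
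\begin{equation}\label{eq:W}
\vec Wf=\Big(\sum_m\sum_{\Gamma\in\ic A_{d+1}}(W_{\Gamma,m}f)^2\Big)^{1/2}\quad\text{is bounded on }L^p,\quad1<p<\infty.
\end{equation}

We return to a fixed $\Gamma$ which is not a side. In \eqref{eq:split}, apply Proposition \ref{prop:H} with $\epsilon=2^{-n}$ to the first term, and Proposition \ref{prop:chain} with $n_0=n$ to each of the sets $\ic J$. By homogeneity, we obtain for all $f\in L^2$, $\sigma>0$ and $n\geq1$ a set $E$ and a size $\nu$ with directions in $\overline\Gamma$ such that
\[
|E|\lesssim2^{-n}\sigma^{-2}\|f\|_2^2,\qquad\|\nu\|\lesssim2^{A_1n}\|f\|_2^2,
\]
and such that outside $E$
\begin{equation}\label{eq:weak}
\begin{aligned}
W_\Gamma f\le\sigma\ &\Longrightarrow\ T_\Gamma f\lesssim n\sigma,\\
\nu((\lambda,\lambda'),\cdot)<\sigma^2\ &\Longrightarrow\ |(S_\lambda-S_{\lambda'})f_\Gamma|\lesssim\sigma.
\end{aligned}
\end{equation}
By \eqref{eq:W} and Lemma \ref{lem:interp}, the single operator $T_\Gamma$ is bounded on $L^p$ for all $1<p<\infty$.

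We use this scalar bound to turn \eqref{eq:weak} into an estimate of strong type. Fix $n$, and for $\sigma\in2^\Z$ let $f^\sigma=f\one_{\{2^{-n}\sigma\le|f|\le2^n\sigma\}}$. Then $\sum_\sigma\|f^\sigma\|_2^2\lesssim n\|f\|_2^2$. Let $E'_\sigma$ be the set where $(T_\Gamma+W_\Gamma)(f-f^\sigma)>\sigma$. The $L^3$ and $L^{3/2}$ bounds give
\[
\sum_\sigma\sigma^2|E_\sigma'|\lesssim\sum_\sigma\Big(\sigma^{-1}\int_{|f|<2^{-n}\sigma}|f|^3+\sigma^{1/2}\int_{|f|>2^n\sigma}|f|^{3/2}\Big)\lesssim2^{-n/2}\|f\|_2^2.
\]
Let $E_\sigma$ and $\nu^\sigma$ be the set and the size in \eqref{eq:weak} for the function $f^\sigma$ at height $2\sigma$. Define
\[
e^2=\sum_\sigma\sigma^2\one_{E_\sigma\cup E_\sigma'},\qquad\mu=\sum_\sigma\nu^\sigma.
\]
Only finitely many directions occur in our constructions, namely endpoints and midpoints of the arcs retained in Section \ref{sec:model}. So $\mu$ is a size with directions in $\overline\Gamma$, and
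\begin{equation}\label{eq:norms}
\|e\|_2\lesssim2^{-n/4}\|f\|_2,\qquad\|\mu\|\lesssim n2^{A_1n}\|f\|_2^2.
\end{equation}

Fix $z$. If $\sigma>e(z)$, then $z\notin E_\sigma\cup E_\sigma'$. If also $\sigma>W_\Gamma f(z)$, then $W_\Gamma f^\sigma(z)\le2\sigma$, and so $T_\Gamma f(z)\le T_\Gamma f^\sigma(z)+\sigma\lesssim n\sigma$. In the same way, if $\sigma>e(z)$ and $\sigma^2>\mu((\lambda,\lambda'),z)$, then $|(S_\lambda-S_{\lambda'})f_\Gamma(z)|\lesssim\sigma$. Taking the infimum over such $\sigma$, we arrive at the pointwise inequalities
\begin{align}
T_\Gamma f&\lesssim n(W_\Gamma f+e),\label{eq:strong1}\\
|(S_\lambda-S_{\lambda'})f_\Gamma|^2&\lesssim\mu((\lambda,\lambda'),\cdot)+e^2.\label{eq:strong2}
\end{align}
With $2^{-n/4}\sim\epsilon$, the estimates \eqref{eq:norms} and \eqref{eq:strong2} give part ii) of $\ic P(d+1)$, with $4A_1+4$ in place of $A$. For the sides in $\ic A_{d+1}$, part ii) is already contained in $\ic P(d)$.

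For part i), we rescale \eqref{eq:strong1} to each $m$. The functions $T_{\Gamma,m}f$ and $W_{\Gamma,m}f$ depend only on the restriction of $\hat f$ to the set where $\arg\zeta\in\Gamma$ and $\psi(2^{-m}\zeta)\neq0$. These sets have bounded overlap. Applying \eqref{eq:strong1} to the restrictions, squaring and summing, we get
\[
\Big(\sum_m\sum_{\Gamma\in\ic A_{d+1}}(T_{\Gamma,m}f)^2\Big)^{1/2}\lesssim n(\vec Wf+\tilde e),\qquad\|\tilde e\|_2\lesssim2^{-n/4}\|f\|_2.
\]
In view of \eqref{eq:W} and Chebyshev's inequality, a second application of Lemma \ref{lem:interp} gives part i) of $\ic P(d+1)$. The induction is complete.

\subsection{Passage to the limit}
Let $f$ be a Schwartz function, and let $\Gamma$ be the arc in $\ic A_D$. By part i) of $\ic P(D)$,
\[
\Big\|\sup_m\max_{\lambda\in\Lambda}|S_{2^m\lambda}f_{\Gamma,m}|\Big\|_p\lesssim\|f\|_p,
\]
uniformly in $k_*$ and $\ic F$. The partial integrals are continuous in $\lambda$. Letting $k_*\to\infty$ and using Fatou's lemma, we may therefore replace $\Lambda$ by $[1,2]$. The sides cover $\Gamma$ up to a countable set, so dominated convergence and Fatou's lemma allow us to let $\ic F$ increase to $\ic A_0$. We add up the finitely many arcs of Definition \ref{def:order} and use \eqref{eq:annulus}. This proves Theorem \ref{thm:main} for Schwartz functions, and the operator extends to $L^p$ by density. \qed

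\begin{proof}[Proof of Corollary \ref{cor}]
On $\R^2$ the convergence is clear for Schwartz functions, and the maximal inequality extends it to $L^p$.

On $\mathbb T^2$, every partial sum is attained at a value of $\lambda$ for which the boundary of $\lambda P$ contains no lattice point. For such $\lambda$, the multiplier $\one_{\lambda P}$ is continuous at each point of $\Z^2$. For bounded multipliers with this property, the transference theorem of Kenig and Tomas \cite{KT} says that an $L^p(\R^2)$ maximal inequality implies the corresponding one on $L^p(\mathbb T^2)$. The convergence then follows from the density of the trigonometric polynomials.
\end{proof}

\end{document}
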